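# Steiner Point Removal with Distortion $O(\log k/\log\log k)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weighted graph with $k$ terminals has a minor on the terminals alone that preserves all terminal distances within a factor $O(\log k/\log\log k)$. The best previous bound was Filtser's $O(\log k)$.

## 1. Introduction

In Steiner point removal we are given an undirected graph $G$ with positive edge lengths $\ell$ and a set $K$ of $k$ terminals. We seek a weighted minor $M$ of $G$, with vertex set $K$, that approximately preserves distances between terminals.

Constant distortion is possible for trees [Gup01] and for graphs excluding a fixed minor [CCL+24]. For general graphs, Kamma, Krauthgamer and Nguyen [KKN15] obtained distortion $O(\log^5k)$, Cheung [Che18] obtained $O(\log^2k)$, and Filtser [Fil18] obtained $O(\log k)$. Chen and Tan [CT24] proved a lower bound of $\Omega(\sqrt{\log k/\log\log k})$, recently raised to $\Omega(\sqrt{\log k})$ by Chandrasekaran, Chekuri, Chen and Zhu [CCCZ26]. We show that the logarithmic upper bound is not tight.

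**Theorem.** *Every graph $G$ with a set $K$ of $k\ge3$ terminals has a weighted minor $M$ with vertex set $K$ such that, for all $t,t'\in K$,*
$$d_G(t,t')\le d_M(t,t')\le O\!\left(\frac{\log k}{\log\log k}\right)d_G(t,t').$$

This also improves the $O(\log k)$ bound of Englert et al. [EGK+14] on the expected distortion of a random minor. The theorem is an existence statement. We do not claim the near-linear running time of [Fil18].

**Overview.** In Filtser's proof the logarithm arises twice: $k$ clusters may compete for a vertex, and there is a union bound over $k^2$ paths. We reduce both counts, locally, to $2^{O(q)}$ with $q=\Theta(\log k/\log\log k)$.

We grow the contracted region outward from a set of *roots*. Each vertex is *labelled* by the root from which it was reached, and it has a cheap route to that root in $M$. Only $2^{O(q)}$ labels occur near any one place. Before each expansion we choose one path, a *connector*, for each pair of nearby labels. Any other path between those labels may be cut arbitrarily, because it can be rerouted through the two roots and the connector. So only the connectors need protection, and they are locally few.

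To keep these detours short, we choose new roots every $\Theta(\log\log k)$ distance scales. Connectors that are unfinished at such a restart may be cut too often. These failures form small groups, which we repair at the end.

Several ingredients are borrowed. Choosing a scale of low growth is the idea behind the 0-extension bound of [FHRT03], and our root selection resembles superclustering [EP04]. We use the exponential shifts of [MPX13], the detour accounting of [Che18, Fil18], and a component-counting argument in the style of [Bec91].

## 2. Preliminaries

Logarithms are binary. We assume that $G$ is connected and that $k$ exceeds a large constant.

By [KNZ14], $G$ has a minor with $O(k^4)$ edges that preserves terminal distances exactly. We may therefore assume that $G$ has $m=O(k^4)$ edges. Scale so that distinct terminals are at distance at least $1$, and subdivide the edges until all have length at most $1$.

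We construct a map $f:V\to K$ that fixes $K$ and has connected fibres. Contracting the fibres gives $M$. Each edge $tt'$ of $M$ receives length $d_G(t,t')$, so $d_M\ge d_G$. Subdivision is harmless. Along a subdivided edge $uv$, the map $f$ equals $f(u)$ on a prefix and $f(v)$ on the rest, so its restriction to the original vertices gives the same minor.

### Heights and relative length

Put $D(v)=1+d_G(v,K)$, and call $h(v)=\log D(v)$ the *height* of $v$. For $v\notin K$, let $\pi(v)$ be the next vertex on a shortest path to $K$. The *stem* of $v$ is the path $v,\pi(v),\pi^2(v),\dots$. For an edge $uv$ define
$$\rho(uv)=\log\Big(1+\frac{\ell(uv)}{\min\{D(u),D(v)\}}\Big).$$
Then
$$|h(u)-h(v)|\le\rho(uv)\le1,\qquad \rho(v\pi(v))=h(v)-h(\pi(v)),\qquad \ell(uv)=\Theta(\rho(uv)D(u)).$$

"Length" refers to $\ell$ and "$\rho$-length" to $\rho$. We write $d_Y$ and $\rho_Y$ for the two distances in $G[Y]$. A walk is *short* if its $\rho$-length is at most $1$. A walk of $\rho$-length $O(1)$ from $v$ has length $O(D(v))$, and $D=\Theta(D(v))$ along it.

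**Lemma 1.** *A walk of length $L$ can be cut into short walks at vertices $v_0,\dots,v_n$, including its ends, with $\sum_iD(v_i)=O(L+D(v_0))$.*

*Proof.* Cut greedily. For $i\le n-2$, the walk from $v_i$ to $v_{i+1}$ extended by one edge has $\rho$-length in $(1,2]$, and hence length $\Omega(D(v_i))$. Each edge is counted at most twice. Finally, $D(v_{n-1}),D(v_n)\le D(v_0)+L$. ∎

### Probabilistic tools

**Lemma 2.** *Let $s_x$, for $x$ in a finite set $\Sigma$, be independent exponential variables of rate $\lambda$, and let $\varepsilon=1/(10\lambda)$. Fix $a_{i,x}\in[0,\infty]$ for $1\le i\le n$. Call $x$ close if, for some $i$, we have $a_{i,x}<\infty$ and*
$$s_x-a_{i,x}\ge\max_y(s_y-a_{i,y})-2\varepsilon .$$
*Then the number $N$ of close elements satisfies $\mathbb E[2^{N/2}]\le4^n$.*

*Proof.* For each $i$, rank $\Sigma$ by decreasing $s_x-a_{i,x}$. Call $B\subseteq\Sigma$ *leading* if each member of $B$ precedes all non-members in some ranking.

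If all members of $B$ are close, then adding $3\varepsilon$ to their variables makes $B$ leading. Comparing densities and using $e^{3\lambda\varepsilon}\le3/2$ gives
$$\Pr[\text{all of }B\text{ is close}]\le(3/2)^{|B|}\Pr[B\text{ is leading}].$$
A leading set is a union of initial segments, one from each ranking. It is determined by the number of new elements that each successive segment contributes. So at most $\binom{a+n-1}{a}$ sets of size $a$ are leading, and
$$\mathbb E[(3/2)^N]=\sum_B2^{-|B|}\Pr[\text{all of }B\text{ is close}]\le\sum_{a\ge0}(3/4)^a\binom{a+n-1}a=4^n .$$
The lemma follows since $\sqrt2\le3/2$. ∎

We also use the following consequence of [HSS11, Theorem 2.1].

**Local lemma.** *Consider finitely many bad events determined by independent variables. Suppose that each has probability at most $p$ and shares variables with at most $\Lambda$ bad events, itself included, where $ep\Lambda<1$. Then with positive probability no bad event occurs. Conditioning on this multiplies the probability of any event that shares variables with at most $n$ bad events by at most $(1-ep)^{-n}$.*

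## 3. The construction

We use absolute constants $c=124,\ \kappa,\ A,\ c_1,\ \gamma,\ C_1,\ C_2,\ b$. They are fixed in this order, each large enough for the proofs below, with $c_1$ and $b$ integers. The constants hidden in Lemmas 1–7 do not depend on $c_1,\gamma,C_1,C_2,b$. Set
$$J=\Big\lfloor\frac{\log\log k}{4b}\Big\rfloor-1,\qquad W=(J+1)b,\qquad q=\Big\lceil\frac{5\log k}{J}\Big\rceil,\qquad \varepsilon=\frac1{50q}.$$
Then $2^{2W}\le\sqrt{\log k}$ and $2^{qJ}>2m$. We will obtain distortion $O(q)$.

Vertices are gradually *claimed*. Initially only the terminals are claimed, and $U$ always denotes the current unclaimed set. When $v$ is claimed it receives a label and a *pointer* $p(v)$ to a neighbour. An edge $\{v,p(v)\}$ is a *pointer edge*. Apart from the repair in Section 6, $f(v)$ will be the terminal reached from $v$ by following pointers.

### 3.1 Generations and roots

We run generations $g=1,2,\dots$ until every vertex is claimed. Let $\Omega=\Omega_g$ be the unclaimed set at the start of generation $g$. We maintain the following invariant, which is clear for $g=1$.

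> **(I)** At the start of generation $g$, all vertices of height at most $(g-1)W$ are claimed. Every claimed vertex has height at most $gW-b/2$ and is connected to a terminal through claimed vertices.

For $0\le i<J$ let $T_i=2^{gW+(i+1)b}$, and let $T=T_{J-1}=2^{(g+1)W-b}$.

Let $R_0$ consist of the vertices of $\Omega$ that have a claimed neighbour. By (I), the claimed vertices on each original edge form a prefix and a suffix, so $|R_0|\le2m$.

A member of $R_i$ is *crowded* if more than $2^q$ members of $R_i$ lie within $d_\Omega$-distance $C_2T_i$ of it. The uncrowded members of $R_i$ are the *roots of rank $i$*. Let $R_{i+1}$ be a maximal set of crowded members at pairwise $d_\Omega$-distance greater than $2C_2T_i$. Then $|R_{i+1}|\le2^{-q}|R_i|$, so $R_J=\emptyset$. The roots have two properties.

- **(R1)** At most $2^q$ roots of rank $i$ lie within $d_\Omega$-distance $C_2T_i/2$ of any vertex.
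- **(R2)** Every $v\in\Omega$ with $h(v)\le gW$ is, for some $i$, within $d_\Omega$-distance $(4C_2+1)2^{-b}T_i$ of a root of rank $i$.

Property (R1) holds because roots are uncrowded. For (R2), follow the stem of $v$ to $R_0$. Then move from a crowded member of $R_i$ to a nearest member of $R_{i+1}$ until a root is reached.

During the generation a clock $\tau$ counts down from $T$ to $1$. Roots of rank $i$ are *awake* whenever $\tau\le T_i$. If $\tau$ is an odd multiple of $2^j$ with $j\ge(g-1)W$, we perform a *step of level $j$*, described in Section 3.4. A generation has at most $2^{2W}$ steps.

Labels are roots of the current generation. An unclaimed vertex $y$ *offers* label $z$ if either $y=z$ and $z$ is awake, or $y$ has a neighbour claimed in this generation with label $z$. A vertex that offers some label is a *source*.

### 3.2 Connectors

The procedure **Connect**$(i)$ considers every pair of distinct labels $z,z'$. It looks for a path in $G[U]$, of length at most $2^i$ and with all heights at most $i$, from a vertex offering $z$ to a vertex offering $z'$. If such paths exist, it chooses one as a *connector*.

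Each connector is cut by Lemma 1 into short paths called *pieces*. The vertices of each piece are partitioned greedily into at most $50q+1$ subpaths of $\rho$-length at most $\varepsilon$, called *cells*. Each piece keeps its own cells. A vertex is *active* in a piece while it belongs to one of that piece's cells.

Some operations below claim disjoint sets called *clusters*. After such an operation, repeat the following in each piece while it has an active claimed vertex. Let $u$ be the first such vertex, and let $v$ be the last active vertex in the same cluster as $u$. Remove the whole interval from $u$ to $v$ from the cells. This is a *jump*. The remaining parts of cells are again cells. A jump splits at most one cell in two, and the cluster meets that cell.

A piece that still has cells when its generation ends is *inherited* by the next generation. If an inherited piece has made more than $C_1q$ jumps in total, it is *abandoned* and its cells are discarded.

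### 3.3 Growth

Give each arc $\pi(v)\to v$ the $\delta$-length $0$, and give every other arc its $\rho$-length. Let $\delta(u,v)$ be the resulting directed distance in $G[U]$. A walk of $\delta$-length $a$ from $u$ to $v$ satisfies $h(u)-h(v)\le a$ and has $\rho$-length at most $2a+h(v)-h(u)$.

The procedure **Grow**$(\Sigma,t)$ takes a set $\Sigma\subseteq U$ of *seeds*, with heights in $[t-100,t-40]$, each with a designated claimed neighbour. Each seed $x$ receives a shift $s_x\in[0,1]$, chosen in Section 5. Its *score* at $v\in U$ is
$$7+s_x-\delta(x,v).$$
If the best score at $v$ is at least $\max\{0,h(v)-t\}$, then $v$ is claimed and joins the cluster of the best seed. Ties are broken by a fixed order of the seeds.

Suppose that $v$ joins the cluster of $x$ and that $u$ lies on a $\delta$-shortest path from $x$ to $v$. A seed beating $x$ at $u$ would also beat it at $v$. The score of $x$ at $u$ exceeds its score at $v$ by $\delta(u,v)\ge\max\{0,h(u)-h(v)\}$. Hence $u$ joins the same cluster.

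We may therefore direct the pointers of each nonempty cluster towards its seed along a $\delta$-shortest-path tree. The seed points to its designated neighbour, and the whole cluster takes that neighbour's label. The definitions give three properties.

- **(G1)** If $\delta(x,v)\le7$ for some seed $x$ and $h(v)\le t$, then $v$ is claimed.
- **(G2)** If $v$ joins the cluster of $x$, then $h(x)-8\le h(v)\le t+8$, and the pointer path from $v$ to $x$ has $\rho$-length at most $c=124$. Only seeds within $\rho_U$-distance $c$ of $v$ can affect the outcome at $v$.
- **(G3)** If the call claims $\pi(v)$ and leaves $v$ unclaimed, then $h(v)>t$.

### 3.4 A step of level $j$

Let $U_0$ be the unclaimed set at the start of the step. The step has five parts.

**1. Preparation.** Call Connect$(j+c_1)$. Define two sets:

- $X$ consists of the $v\in U$ with $j\le h(v)<j+1$ that lie within $\rho_U$-distance $1$ of a source.
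- $Z$ consists of the $v\in U$ with $j-2\le h(v)\le j+40$ and $\delta(y,v)\le6$ for some source $y$ of height in $[j-1,j+2]$.

A cell that meets $Z$ is *threatened*. For each threatened cell fix such a pair $(y,v)$ with $v$ in the cell. Let $\sigma(y)$ be the maximal unclaimed initial part of the stem of $y$.

**2. Planting.** Choose a maximal family of these paths $\sigma(y)$ at pairwise $\rho_U$-distance greater than $1$. Claim each chosen path as a cluster, called a *needle*, with pointers $\pi$ and a label offered by $y$.

By maximality, each threatened cell has a *guide*: a walk in $G[U_0]$ of $\delta$-length at most $7$ that goes from a needle to $\sigma(y)$, up to $y$, and on to $v$. After planting, call Connect$(i)$ for all integers $i$ with $(g-1)W<i\le j-3$.

**3. Climbing.** If the end of a guide is unclaimed, its *tip* is the vertex following its last claimed vertex. That claimed vertex is the tip's designated neighbour. For $i=0,1,\dots,j+47$, call Grow$(\Sigma,i+41)$, where $\Sigma$ consists of the current tips of height less than $i+1$.

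**4. Clearing.** In each remaining part of a threatened cell, choose as a seed an end vertex with a neighbour claimed in part 2 or 3, and designate that neighbour. Call Grow$(\Sigma,j+81)$ with these seeds.

**5. Filling.** Let $S$ be the set of current sources within $\rho_U$-distance $1$ of $X\cap U$. All distances in this part refer to $U$ at its start.

- (a) From each $y\in S$, claim the stem for as long as it lies in this $U$ and has height at least $j-2$. Use pointers $\pi$. Give each such vertex a label offered by one of the sources from which it was reached.
- (b) Claim all other vertices within $\rho_U$-distance $1$ of $S$, with pointers along a shortest-path forest towards $S$.
- (c) While there is an unclaimed $v$ with $h(v)\le j+40$ such that $\pi(v)$ was claimed in this filling, claim $v$ with pointer $\pi(v)$.

In (b) and (c), $v$ takes the label of $p(v)$.

An *operation* is a planting, a call to Grow, or a filling.

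**Lemma 3.** *The step is well defined and claims all of $X$. Every vertex it claims has height at most $j+96$. Filling claims no active vertex.*

*Proof.* We claim that at the start of climbing round $i$, the unclaimed final segment of each guide has all heights at least $i-7$. This is trivial for $i=0$. If the tip in round $i-1$ had height at least $i$, it follows from the bound on the guide's $\delta$-length. Otherwise the tip was a seed, and it follows from (G1). So the climbing seeds have admissible heights.

All heights on a guide are at most $j+47$. Hence the end of every guide is claimed by the end of the last round. Each remaining part of a threatened cell is therefore a proper part, so it is adjacent to an endpoint of a jump made in this step. Thus the clearing seeds exist, and their heights lie in $[j-3,j+41]$. By (G1), clearing claims all these parts.

No active vertex now lies in $Z$, since the connectors from part 2 have heights at most $j-3$. Each $y\in S$ has height in $[j-1,j+2)$ and is within $\rho_{U_0}$-distance $2$ of an original source with height in the same range. Hence filling claims only vertices of $Z$.

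A vertex of $X$ that is still unclaimed before filling is within distance $1$ of a current source: follow its original path to a source, stopping before any claimed vertex. So filling claims it. The height bound follows from (G2). ∎

## 4. Deterministic properties

Everything in this section holds for all choices of shifts.

**Lemma 4 (pointers descend).** *Any pointer path of claimed vertices from $v$ to $v'$ has $\rho$-length at most $\kappa(h(v)-h(v')+\kappa)$. Consequently the pointers are acyclic, and every such path has length $O(D(v))$.*

*Proof.* A *block* is a cluster of Grow or the set claimed by one filling. Pointer paths inside a block have $\rho$-length $O(1)$. Define
$$\psi(v)=\begin{cases}h(v)&\text{for terminals and needle vertices,}\\ i+3&\text{in climbing round }i,\\ h(x)+20&\text{in the clearing cluster of seed }x,\\ j+30&\text{in a filling of level }j.\end{cases}$$
Then $\psi$ is constant on each block, and $|\psi-h|=O(1)$. By (G2) and the seed heights, climbing vertices have $\psi\le h+18$. All vertices claimed by Grow$(\Sigma,t)$ have $\psi\le h+28$ and $\psi\le t-20$. With (G3) and rule (c), this gives the following fact between operations:

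> $(*)$ If $v$ is unclaimed and $\pi(v)$ lies in a block, then $\psi(\pi(v))\le h(v)-10$.

So a needle pointer decreases $\psi$ by at least its $\rho$-length. We check that a pointer leaving a block decreases $\psi$ by at least $1$.

- A seed of climbing round $i$ points to an earlier round or to a needle vertex of height less than $i+2$.
- A clearing seed $x$ points to a needle or climbing vertex, which has $\psi\le h(x)+19$.
- A pointer leaving a filling starts at a vertex $v$ from (a), so $h(v)<j+2$. If $\pi(v)$ was claimed earlier, then $\psi(\pi(v))\le h(v)$, using $(*)$. Otherwise $h(\pi(v))<j-2$. Then $\pi(v)$ is later claimed either by planting or Grow, with $\psi<j+26$, or by a filling of level less than $j$.

The $\rho$-length is therefore $O(\psi(v)-\psi(v')+1)$, which proves the first claim. After $\rho$-length $s$, the path has height at most $h(v)+\kappa-s/\kappa$. Its length is thus bounded by a geometric series with sum $O(D(v))$. ∎

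**Lemma 5 (speed).** *Suppose that $u$ is a source or has been claimed in the current generation, and that $d_\Omega(u,v)\le L$. Within $O(L+D(u))$ time units, either $v$ is claimed or the generation ends.*

*Proof.* Cut a shortest path in $G[\Omega]$ as in Lemma 1. Suppose $v_{i-1}$ is a source or is claimed. Then $v_i$, for as long as it is unclaimed, lies within $\rho_U$-distance $1$ of a source. By Lemma 3 it is claimed no later than the next step of level $\lfloor h(v_i)\rfloor$. Such steps are at most $2D(v_i)$ time units apart. Sum over $i$. ∎

**Lemma 6 (routes to roots).** *Let $v$ be claimed in a step of level $j$, with label $z$ of rank $i$.*

1. *There is a walk in $G[U_0]$ of length $O(2^j)$ from $v$ to a vertex that offered $z$ at the start of the step.*
2. *We have $D(v)=O(T_i)$. There is a walk of claimed vertices of $\Omega$ from $v$ to $z$, of length $O(T_i)$, whose non-pointer edges $uu'$ satisfy $\sum D(u)=O(T_i)$.*

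*Proof.* For a vertex claimed in parts 2–4, follow pointers to a needle and then ascend the needle to its source. For a filling vertex, follow pointers to a vertex of (a) and then ascend to the source that supplied its label. If that source obtained the label from a neighbour claimed in this step, cross to the neighbour and continue as before.

By Lemma 4 this walk has length $O(2^j)$, which proves statement 1. It consists of claimed vertices, has at most one non-pointer edge, and ends at a vertex $y$ with $h(y)\ge j-1$.

Either $y=z$, or $y$ has a neighbour labelled $z$ in an earlier step. By Lemma 3 that step has level at least $j-98$. The two clock values therefore differ by $\Omega(2^j)$. Iterate until $z$ is reached. All steps involved occur at clock values at most $T_i$, so the sum of $2^{\text{level}}$ over them is $O(T_i)$. Each contributes at most two non-pointer edges. This proves statement 2. ∎

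**The invariant.** We can now verify (I) for generation $g+1$. Consider a vertex of $\Omega$ of height at most $gW$ and the root given by (R2). By Lemma 5, the vertex is claimed within time $O((C_2+1)2^{-b}T_i)<T_i/2$ after that root wakes. All claimed heights are at most $(g+1)W-b+96\le(g+1)W-b/2$. Connectivity follows from Lemma 6, since every root has a previously claimed neighbour.

Pieces of generation $g$ have heights at most $(g+1)W-b+c_1$. They are therefore entirely claimed by the end of generation $g+1$.

Say that an operation is *near* a path $Q$ if it claims a vertex of $Q$, or has a seed within $\rho_U$-distance $c$ of an unclaimed vertex of $Q$. For Grow the first condition implies the second, so nearness is determined before the shifts are chosen.

**Lemma 7.** *At most $A=O(1)$ operations of generation $g$ are near any given short path $Q\subseteq\Omega_g$.*

*Proof.* Fix $v\in Q$. Seeds are always claimed. So after the first near operation, some vertex within $\rho_\Omega$-distance $c$ of $Q$ has been claimed in this generation. By Lemma 5, all near operations occur in a time window of length $O(D(v))$.

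By Lemma 3 their steps have level at least $h(v)-O(1)$, and the window contains $O(1)$ such steps. Within one step, only climbing rounds $i=h(v)\pm O(1)$ can be near $Q$, and there are three other operations. ∎

**Lemma 8 (sparsity).** *Fix a constant $C$, and let $C_2$ be large enough in terms of $C$. For every $v\in\Omega_g$ and $a>0$, at most $2^{3q}$ pieces of generation $g$ contain a vertex $u$ with $D(u)\ge a$ and $d_{\Omega_g}(u,v)\le Ca$. The generation has at most $2^{3qJ}$ pieces in total.*

*Proof.* Suppose such a piece comes from Connect$(i')$ in a step of level $j$ at clock value $\tau$. Let $z$ be either label of its connector, and let $i$ be the rank of $z$. Since $z$ is awake,
$$a\le2^{i'}\le2^{j+c_1}\le2^{c_1}\tau\le2^{c_1}T_i .$$
Lemma 6 gives $d_\Omega(v,z)=O((C+1)2^{c_1}T_i)$, which is at most $C_2T_i/2$. By (R1), at most $J2^q$ labels are possible.

A generation has $\operatorname{polylog}k$ calls to Connect. By Lemma 1 and (I), each connector has $O(2^{2W})$ pieces. The count is thus at most $(J2^q)^2\operatorname{polylog}k\le2^{3q}$. Similarly, the total is at most $(2m)^2\operatorname{polylog}k\le2^{3qJ}$. ∎

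Every use of Lemma 8 below has $C$ depending only on $c$ and $\gamma$.

## 5. Choosing the shifts

We maintain that, between operations, each piece has at most $2^q$ cells. Consider a call to Grow in a step of level $j$, and condition on the past.

**Each cell has at most $2^{5q}$ seeds within $\rho_U$-distance $c$.** A guide has length $O(2^j)$, because its arcs of positive $\delta$-length have total length $O(2^j)$ and each of its other arcs increases $D$ by its own length. So each seed in question comes from a piece that has a vertex with $D\ge2^{j-2}$ within $d_\Omega$-distance $O(2^j)$ of the given cell. Apply Lemma 8 to generations $g$ and $g-1$, using $\Omega_g\subseteq\Omega_{g-1}$. There are at most $2\cdot2^{3q}$ such pieces, and each supplies at most $2^q$ seeds.

For a family $\mathcal F$ of $n$ cells, let $N(\mathcal F)$ be the number of clusters of this call that meet them. By (G2), it depends on at most $n2^{5q}$ shifts. Choose a vertex $v_i$ in the $i$th cell and put $a_{i,x}=\delta(x,v_i)$. Cells have $\rho$-length at most $\varepsilon$. Hence a seed whose cluster meets one of them is close in the sense of Lemma 2, with $\lambda=5q$.

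First take independent exponential shifts of rate $5q$, each conditioned to be at most $1$. For the relevant shifts, this conditioning event has probability at least $(1-e^{-5q})^{n2^{5q}}\ge2^{-n}$. Therefore $\mathbb E[2^{N(\mathcal F)/2}]\le8^n$.

For each piece of the current generation define a bad event: its $n$ current cells meet more than $6n+12q$ clusters. By Markov's inequality this event has probability at most $2^{-6q}$. By Lemma 8, the shifts relevant to any one cell or piece are shared with at most $2^{3q}$ bad events.

**We draw the shifts conditioned on no bad event occurring.** The local lemma permits this. Since $(1-e2^{-6q})^{-n2^{3q}}\le2^n$, it also gives, for every family $\mathcal F$ of $n$ cells, inherited or not,
$$\mathbb E\big[2^{N(\mathcal F)/2}\big]\le16^n. \tag{1}$$

In a planting, each cell meets at most one needle. Thus, during a piece's own generation, an operation that starts with $n$ cells adds at most $6n+12q$ jumps and at most that many cells. By Lemma 7, the piece makes $O(q)$ jumps and has $O(q)$ cells during that generation, with constants independent of $C_1$. The abandonment rule keeps the number of cells $O(q)$ afterwards. This maintains the bound $2^q$.

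An inherited piece need not lie in $\Omega$, so Lemma 7 applies only to its individual cells. The next lemma handles these pieces.

**Lemma 9.** *The shifts can be chosen so that there is no set of $J$ abandoned pieces that are at pairwise $\rho$-distance greater than $2c$ and are connected under the relation "$\rho$-distance at most $\gamma$".*

*Proof.* A piece inherited by generation $g$ has a vertex above height $(g-1)W$ and no vertex above height $gW-b+c_1$. For large $b$ this has two consequences. Pieces inherited by different generations are more than $\gamma$ apart. Also, by (I), walks of $\rho$-length at most $\gamma$ from a piece inherited by generation $g$ stay in $\Omega_{g-1}$.

Fix the history up to the start of generation $g$. By Lemma 8, the relation defines a graph on its inherited pieces with at most $2^{3qJ}$ vertices and degree at most $2^{3q}$. The standard bound on connected subsets shows that there are at most
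$$2^{3qJ}(e2^{3q})^J\le2^{7qJ}$$
candidate sets of $J$ pieces satisfying both distance conditions.

Fix a candidate set. Call its $O(qJ)$ cells at the start of the generation *original*. Each lies in $\Omega_g$, so at most $A$ operations are near it. At a given operation, a current cell has *class $a$* if this is the $a$th operation near the original cell containing it. Summing over the operations of the generation, define:

- $n_a$, the number of class-$a$ cells;
- $N_a$, the number of pairs (piece, cluster) such that the cluster meets a class-$a$ cell of the piece.

Then $n_1=O(qJ)$ and $n_{a+1}\le n_a+N_a$. The set makes at most $\sum_aN_a$ jumps in this generation.

By (G2), no cluster of Grow meets two pieces of the set. In a planting, $N_a$ increases by no more than $n_a$ does. By (1), the running value of $2^{N_a/2}16^{-n_a}$ is therefore a supermartingale. So, except with probability $A2^{-8qJ}$,
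$$N_a\le8n_a+16qJ\qquad\text{for all }a\le A.$$
In that case the $J$ pieces make $O(qJ)$ jumps over both generations. For large $C_1$ they cannot all be abandoned.

Since $A2^{-8qJ}2^{7qJ}<1$, some outcome of the generation works for all candidate sets. Fix such an outcome and continue to the next generation. ∎

From now on, fix shifts as in Lemma 9. By Lemma 4, the final pointers form a forest rooted at $K$.

## 6. Repairing abandoned pieces

Choose a maximal family of abandoned pieces at pairwise $\rho$-distance greater than $2c$, and choose a *centre* vertex on each. Under the relation "$\rho$-distance at most $\gamma$", each component of this family has fewer than $J$ pieces, by Lemma 9.

Let $r=2c+2$. The *region* of a component consists of the vertices within $\rho$-distance $r$ of its centres. Every abandoned piece lies in a region. Regions contain no terminals, because centres have height at least $W-1>r$. We take $\gamma=2r+\kappa(\kappa+r+1)$, so distinct regions are more than $\kappa(\kappa+r+1)$ apart.

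For each centre, follow its pointer path until it ends or is about to enter a different region. Call the vertices visited *protected*. In each region, redirect the pointers of the unprotected vertices along a $\rho$-shortest-path forest towards the region's centres. This forest stays in the region. All other pointers are unchanged.

Follow the new pointers from a vertex $v_1$ in a region. Within $\rho$-length $r$ they reach a protected vertex $u$. They then agree with the old pointers until they reach a terminal or a vertex $v_2$ of a different region. In the latter case Lemma 4 gives
$$h(v_2)\le h(u)-r-1\le h(v_1)-1.$$
In either case the length travelled is $O(D(v_1))$. Before its first region, a path follows old pointers.

The new pointers therefore lead from every vertex $v$ to a terminal, which we define to be $f(v)$. The fibres of $f$ are connected, and summing a geometric series gives
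$$d_G(v,f(v))=O(D(v)). \tag{2}$$
Each vertex of a region has the same image as one of the region's centres. So **$f$ takes at most $J$ values on each region.**

## 7. The distortion

Write $\Delta(u,v)=d_M(f(u),f(v))$. By (2), every edge $uv$ has $\Delta(u,v)=O(D(u))$. Below, pointers and pointer edges are the original ones.

**Lemma 10.** *Suppose a walk from $u$ to $v$ stays within $\rho$-distance $c+1$ of $u$ and has $n$ non-pointer edges. Then $\Delta(u,v)=O((n+J)D(u))$. If the walk lies in a region, then $\Delta(u,v)=O(JD(u))$.*

*Proof.* The walk meets at most one region. Deleting its non-pointer edges leaves at most $n+1$ subtrees of the pointer forest. From a vertex of such a subtree, the new pointers agree with the old ones until they reach the region or the root of the subtree. So $f$ takes at most $n+1+J$ values on the walk, and at most $J$ if the walk lies in a region.

These terminals span a connected subgraph of $M$. By (2), all its edges have length $O(D(u))$. ∎

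**Connectors are cheap.** A piece that is not abandoned makes $O(q)$ jumps. By Lemma 3, each of its vertices is eventually removed by a jump. Jump intervals are nested or disjoint, so the maximal ones partition the piece.

Replace each maximal interval by a walk of pointer edges inside its cluster, either through the seed or along the needle. The resulting walk stays within $\rho$-distance $c+1$ of the start of the piece and has $O(q)$ non-pointer edges. Lemma 10 gives $\Delta(u,v)=O(qD(u))$ for the ends $u,v$ of the piece. The same bound holds for abandoned pieces, which lie in regions. By Lemma 1, the ends $y,y'$ of any connector from Connect$(i)$ satisfy
$$\Delta(y,y')=O(q2^i). \tag{3}$$

**Routes to roots are cheap.** Cut the walk of Lemma 6(2) by Lemma 1 and apply Lemma 10 to each part. If $v$ has or offers label $z$ in generation $g$, we obtain
$$\Delta(v,z)=O(JT)=O\big(q2^{(g-1)W}\big), \tag{4}$$
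because $J2^{2W}\le J\sqrt{\log k}=O(q)$.

**Lemma 11.** *Let $Q$ be a short path that is entirely unclaimed just before some operation. If that operation claims both ends $u,v$ of $Q$, then $\Delta(u,v)=O(qD(u))$.*

*Proof.* In a planting, $u$ and $v$ lie on the same needle at heights differing by at most $1$, and Lemma 10 applies.

Otherwise, let the operation belong to a step of level $j$ in generation $g$, and let $z,z'$ be the labels of $u,v$. By (I), $D(u)>2^{(g-1)W}$, so the bound in (4) is $O(qD(u))$. This settles the case $z=z'$.

If $z\ne z'$, it suffices to find a connector for this pair from a call Connect$(i)$ with $2^i=O(D(u))$. Indeed, if its ends are $y,y'$, then (3) and (4) bound the route $u,z,y,y',z',v$.

Suppose first that the operation is a call to Grow. Extend $Q$ at both ends along pointers, stopping just before the needles. This walk was unclaimed immediately after the planting, and its ends then offered $z$ and $z'$. By Lemma 4, it has length at most $2^i$ and heights at most $i$ for an integer $i$ with $h(u)\le i\le h(u)+O(1)$. If $i\le j-3$, the call Connect$(i)$ in part 2 supplied the connector.

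In the remaining cases, either $i>j-3$ or the operation is a filling. In both, $2^j=O(D(u))$. Extend $Q$ at both ends using Lemma 6(1). This gives a walk in $G[U_0]$, of length $O(2^j)$ and with heights at most $j+O(1)$, whose ends offered $z$ and $z'$ at the start of the step. For large $c_1$, the call Connect$(j+c_1)$ supplied the connector. ∎

**Proof of the Theorem.** Let $Q$ be any short path of non-terminals, with ends $u,v$. We first show that
$$\Delta(u,v)=O(qD(u)). \tag{5}$$
Let $g$ be the first generation that claims a vertex of $Q$. Then $Q\subseteq\Omega_g$. By (I), all heights on $Q$ are at most $(g+1)W$, so all of $Q$ is claimed by the end of generation $g+1$.

Take the first operation that claims a vertex of $Q$. Apply Lemma 11 to the subpath between the first and last vertices it claims. Delete that subpath, pay $O(D(u))$ for each of the at most two adjacent edges, and recurse on the at most two remaining subpaths.

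Along any branch of this recursion the operations are distinct and occur in time order. By Lemma 7, at most $A$ of them belong to generation $g$. Once an operation of generation $g+1$ is used, the current subpath lies in $\Omega_{g+1}$, so at most $A$ belong to that generation. Lemma 11 is therefore applied at most $2^{2A}=O(1)$ times, which proves (5).

Now take distinct terminals $t,t'$ and a shortest path between them. By splitting at intermediate terminals, we may assume that its interior contains none. Cut the interior by Lemma 1 and apply (5) to each part. The two end edges cost $O(1)$. Since $d_G(t,t')\ge1$,
$$d_M(t,t')=O\big(q\,(d_G(t,t')+1)\big)=O\!\left(\frac{\log k}{\log\log k}\right)d_G(t,t').\qquad∎$$

The optimal distortion for general graphs thus lies between $\Omega(\sqrt{\log k})$ and $O(\log k/\log\log k)$. Closing this gap remains open.
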